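\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\title{Lattice tilings by compactly supported functions\\ and bounded measurable sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\D}{{\rm d}}
\newcommand{\supp}{{\rm supp}\,}
\newcommand{\step}[1]{\vspace{2mm}\noindent{\bf #1}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\begin{document}

\maketitle

\begin{abstract}
A set which tiles $\R^d$ by translations need not admit a periodic tiling. We show that every bounded measurable tile nevertheless admits a multiple tiling by a lattice. More generally, if the translates of a compactly supported integrable function along a set of bounded density add up to a nonzero constant, then so do its translates along some lattice. For compact supports, this answers in every dimension a question of Kolountzakis and Lev and of Liu. Nothing is assumed about the boundary of the tile or the local complexity of the tiling. It follows that every bounded translational tile has a Riesz basis of exponentials. We also show that the counting measure of the translation set is a finite sum of discrete measures, each of which has a period.
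\end{abstract}

\section{Introduction}\label{sec1}

A function $f\in L^1(\R^d)$ {\em tiles at level} $\gamma$ with a multiset $\Lambda\subset\R^d$ if
$$ \sum_{\lambda\in\Lambda} f(x-\lambda)=\gamma \quad\mbox{for almost all }x\in\R^d. $$
For the indicator function of a set, this describes a tiling if $\gamma=1$ and a multiple tiling if $\gamma\in\N$. By the theorem of Venkov \cite{Ven54} and McMullen \cite{McM80}, a convex body which tiles by translations also tiles with a lattice. For general sets, it was long expected that a periodic tiling would exist. This is true for bounded regions of the line \cite{LW96} and for finite subsets of $\Z^2$ \cite{Bha20}. It was disproved in high dimensions by Greenfeld and Tao \cite{GT24}, and a counterexample in $\R^3$ has been announced in \cite{OAI26}.

The last example is a finite union of lattice cubes, so it does tile with a lattice at a higher level. One may ask whether a change of the level always suffices. Liu \cite{Liu21}, following Kolountzakis and Lev \cite{KL16}, asked whether there is an integrable function which tiles by translations, but with no lattice at any level. The special case of convex polytopes is Problem 7.3 of Gravin, Robins and Shiryaev \cite{GRS12}.

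The published results known to us proceed by showing that $\Lambda$ is a finite union of translated lattices. This holds for compactly supported functions on the line (\cite{LM91}, \cite{KL96}), for convex polygons other than parallelograms \cite{Kol00}, and for three-dimensional convex polytopes other than two-flat zonotopes \cite{GKRS13}. Liu \cite{Liu21} proved that such a union can always be replaced by one lattice; the case of convex polygons was also obtained by Yang \cite{Yan18}. The polytopes which tile with a given lattice were characterized by Lev and Liu \cite{LL19}. For $d\ge 2$, however, already the cube has tilings which are not of this form, and a measurable set has no faces with which one could argue. We show here that a lattice exists for every compactly supported function and in every dimension. This is Theorem \ref{Thm2}. We obtain no bound for the new level, and functions with unbounded support are not treated.

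One step of the proof resembles the classification of local tensor valuations by Hug and Schneider \cite{HS17}. There, local determination takes the place of a regularity assumption. Each direction space $E$ is treated separately, translation invariance along $E$ splits off a Hausdorff measure, and what remains is a simpler object on $E^\perp$, which can be classified. We apply a similar reduction to the translation set. Averaging along $E$ produces weights on $E^\perp$. For the relevant subspaces, and after taking differences, these weights are locally determined and take only finitely many values, so that the argument can be repeated in $E^\perp$. In contrast to \cite{HS17}, the direction spaces are not supplied by faces and have to be constructed.

Several ideas are borrowed. The dilation argument goes back to Tijdeman \cite{Tij95}. Kari and Szabados \cite{KS20} used it to decompose configurations on $\Z^d$ into periodic ones; see also \cite{GT21}, and \cite{HK25} for Delone sets. In these works a finitely supported annihilator is at hand, whereas we must first produce one. We do so by a count over F{\o}lner sets, in the spirit of \cite{Ele03}. Invariant measures on spaces of tilings were used by Bhattacharya \cite{Bha20}, and zero sets of exponential sums by Liu \cite{Liu21}.

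Section \ref{sec2} fixes the notation and quotes three tools, and Section \ref{sec3} states the results. In Section \ref{sec4}, the main theorem is reduced to Theorems \ref{Thm4} and \ref{Thm5}. The first of these is prepared in Section \ref{sec5} and proved in Section \ref{sec6}; the second is proved in Section \ref{sec7}.

\section{Notation}\label{sec2}

By $V$ we denote a finite-dimensional Euclidean space, by $B(x,r)$ its closed balls, and by $\Ha^k$ the $k$-dimensional Hausdorff measure. We put $e(t):=e^{2\pi it}$ and $\widehat f(\xi):=\int f(x)e(-\langle \xi,x\rangle)\,\D x$. A multiset $\Lambda$ has {\em bounded density} if its counting measure $\delta_\Lambda$ is bounded on balls of radius one.

An atomic real measure $c$ is identified with its weight function $x\mapsto c(\{x\})$. It is {\em $C$-sparse} if it has at most $C$ atoms in each ball of radius one and $|c(x)|\le C$ for all $x$. It is {\em sparse} if this holds for some $C$, and of {\em finite type} if, in addition, it has only finitely many different weights. Convolution with a finitely supported real measure preserves sparseness and finite type.

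We write $\Delta_v:=\delta_0-\delta_v$, and $\sigma_v$ is the uniform probability measure on the segment $[0,v]$. Thus $\partial_v\sigma_v=\Delta_v$, where $\partial_v$ is the directional derivative. For $n\in\Z$, the measure $\Delta_{nv}$ is the convolution of $\Delta_v$ with a finitely supported measure.

Let $E$ be a $k$-dimensional linear subspace and $\nu$ a locally finite measure which is invariant under translations from $E$. On $x+E$, the measure $\nu$ is a multiple of $\Ha^k$. The factor is denoted by $\nu^E(x)$ and is called the {\em weight} of $\nu$ at $x$. For $\varepsilon>0$, the set $\{x:|\nu^E(x)|\ge\varepsilon\}$ is a locally finite union of translates of $E$.

For a closed subgroup $H\subset V$, the identity component $H^0$ is a linear subspace, and $H/H^0$ is a discrete subgroup of $V/H^0$. We put
$$ \Q H:=\bigcup_{N\in\N}N^{-1}H,\qquad H^*:=\{\xi\in V:\langle\xi,h\rangle\in\Z\mbox{ for all }h\in H\}.$$
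The group of connected components of $H^*$ is ${\rm Hom}(H/H^0,\Z)\cong\Z^r$, where $r$ is the rank of $H/H^0$. Let $L$ be a lattice of full rank in a subspace $U$. A closed subgroup $H\subset U$ is {\em $L$-rational} if $H^0$ is spanned by vectors of $L$ and $H\subset H^0+\Q L$. In this case, $L\cap H$ and $H$ have the same linear hull.

An {\em exponential sum} on $\Z^r$ is a finite linear combination of homomorphisms $\Z^r\to\C^\times$. We use the following known facts.\\[1mm]
(L) The zero set of an exponential sum is a finite union of cosets of subgroups of $\Z^r$ (Laurent \cite{Lau84}; see also \cite{ESS02}).\\[1mm]
(B) If a complex algebraic set is the union of an increasing sequence of algebraic subsets, then it equals one of them (apply Baire's theorem to each irreducible component).\\[1mm]
(FK) If $T_1,\dots,T_k$ are commuting measure preserving transformations of a probability space and $\PP(A)>0$, then $\liminf_{N\to\infty}\frac1N\sum_{n=1}^N\PP(T_1^{-n}A\cap\dots\cap T_k^{-n}A)>0$ (Furstenberg and Katznelson \cite{FK78}).

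\section{Formulation of Results}\label{sec3}

The closest earlier result is the following theorem of Liu \cite{Liu21}. It will not be used.

\begin{theorem}\label{Thm1}
If $f\in L^1(\R^d)$ tiles with a finite union of translated lattices, then $f$ tiles with a lattice, possibly at another level.
\end{theorem}

For compactly supported functions, we remove the assumption on the structure of the translation set.

\begin{theorem}\label{Thm2}
Let $f\in L^1(\R^d)$ have compact support. If $f$ tiles at a nonzero level with a multiset of bounded density, then $f$ tiles at a nonzero level with a lattice.
\end{theorem}

If $f\ge 0$, then bounded density is automatic, as one sees by integrating the tiling equation over balls. Grepstad and Lev \cite{GL14} (for Riemann measurable sets) and Kolountzakis \cite{Kol15} proved that a bounded measurable set which tiles multiply with a lattice has a Riesz basis of exponentials. Hence we obtain the following.

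\begin{corollary}
Let $\Omega\subset\R^d$ be a bounded measurable set which admits a tiling, or a multiple tiling, by translations. Then $\Omega$ admits a multiple tiling by a lattice, and $L^2(\Omega)$ has a Riesz basis of exponentials.
\end{corollary}

An orthogonal basis of exponentials need not exist, even for tiles at level one \cite{KM06}. The proof of Theorem \ref{Thm2} also gives information on the original translation set.

\begin{theorem}\label{Thm3}
Let $c$ be a measure of finite type on $\R^d$, and suppose that $f*c$ is constant for some nonzero $f\in L^1(\R^d)$ with compact support. Then $c$ is a finite sum of sparse measures, each of which has a nonzero period.
\end{theorem}

Theorem \ref{Thm2} rests on two further results. Roughly, the first says that if $\widehat f$ does not vanish on most of $H^*$, then the tiling has periods outside $\Q H$. The second says that all periods seen from suitable points of the tiling come from a single lattice.

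We call a set $\cM\subset\Z^r$ {\em thin} if, for some $N\in\N$, the set $\cM\cap N\Z^r$ is contained in finitely many subgroups of rank less than $r$. For $r=0$, this means that $\cM$ is empty. Finite unions of thin sets are thin, and so are preimages of thin sets under homomorphisms with finite cokernel. A coset which does not contain $0$ is disjoint from some $N\Z^r$. Therefore, by (L), an exponential sum which vanishes on a set that is not thin vanishes on some $N\Z^r$.

For $f\in C_c(V)$ and a closed subgroup $H$, let $\cM(f,H)$ be the set of components of $H^*$ on which $\widehat f$ is not identically zero. We say that $H$ is {\em active} for $f$ if $\cM(f,H)$ is not thin. A measure is {\em $H$-admissible} if it is a convolution of finitely many factors (possibly none) of the following kinds:\\[1mm]
(i) $\Delta_v$ with $v\notin\Q H$,\\[1mm]
(ii) a finitely supported probability measure on $\Q H$,\\[1mm]
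(iii) $\sigma_w$ with $w\in H^0\setminus\{0\}$.

\begin{theorem}\label{Thm4}
Let $f\in C_c(V)$, and let $c$ be a measure of finite type with $f*c=0$. If $H$ is active for $f$, then $\beta*c=0$ for some $H$-admissible measure $\beta$.
\end{theorem}

Now let $\PP$ be a translation invariant probability measure on the set of nonzero $C$-sparse measures $\mu$ on $\R^d$ with positive integer weights. A {\em random measure} is a nonnegative measure which depends measurably and translation equivariantly on $\mu$ and is bounded on balls of radius one, uniformly in $\mu$. It need only be defined on an invariant set of probability one. A {\em random set} is a subset of $\supp\mu$ depending on $\mu$ in the same way. It is {\em null} if it is almost surely empty. All inclusions between random sets are understood almost surely.

Let $\nu$ be a random measure and $H\cong\R^k\times\Z^r$ a closed subgroup. We average $\delta_h*\nu$ over $h$ in growing centred cubes of $H$. By the pointwise ergodic theorem, applied to countably many test functions, these averages almost surely converge vaguely. The limit $\nu_H$ is an $H$-invariant random measure with the same expectation as $\nu$. We define
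$$ X_H:=\{x\in\supp\mu:\mu_H(x+H)>0\}.$$
Equivalently, $X_H$ consists of the points of $\supp\mu$ at which the weight of $\mu_H$ with respect to $H^0$ is positive.

\begin{theorem}\label{Thm5}
There are a subspace $U\subset\R^d$, a lattice $L$ in $U$, a random set $X$ which is not null, and a family $\cW$ of $L$-rational subspaces, containing $\{0\}$, with the following property. For each $W\in\cW$ there is an $L$-rational subspace $W^+\supset W$ such that, with $H_W:=W+(L\cap W^+)$,\\[1mm]
$\rm (a)$ $W+\R w\in\cW$ for all $w\in L\cap W^+$,\\[1mm]
$\rm (b)$ $X\subset X_{H_W}$,\\[1mm]
$\rm (c)$ $X\cap X_{W+\Z v}$ is null for each $v\in\R^d\setminus\Q H_W$.
\end{theorem}

\section{Auxiliary Results}\label{sec4}

We collect the properties of the sets $X_H$ and then deduce Theorem \ref{Thm2} from Theorems \ref{Thm4} and \ref{Thm5}.

\begin{lemma}\label{L1}
For fixed closed subgroups and random measures, the following holds almost surely.\\[1mm]
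$\rm (a)$ If $\theta$ is an $H$-invariant random measure, $x\in\supp\mu$ and $\theta(x+H)>0$, then $x\in X_H$.\\[1mm]
$\rm (b)$ If $H\subset H'$ and $H'/H$ is compact, then $X_H\subset X_{H'}$.\\[1mm]
$\rm (c)$ If $H_1^0=H_2^0=E$ and $X_{H_1}\cap X_{H_2}$ is not null, then $(H_1+H_2)/E$ is discrete and $X_{H_1}\cap X_{H_2}\subset X_{H_1+H_2}$.\\[1mm]
$\rm (d)$ Let $\nu$ be a random measure which is invariant under a subspace $E$, and let $v\notin E$. If $x\in\supp\mu$ and $\limsup_{N\to\infty}\frac1N\sum_{n=1}^N\nu^E(x+nv)>0$, then $x\in X_{E+\Z v}$.
\end{lemma}

\begin{proof}
Let $\nu,\theta$ be random measures, where $\theta$ is $H$-invariant. We claim that, almost surely, for all $x$,
\begin{equation}\label{1}
\nu(x+H)>0\mbox{ and }\theta(x+H)>0\quad\Longrightarrow\quad \nu_H(x+H)>0.
\end{equation}
Put $E=H^0$ and $Z=\{x:\theta^E(x)\ge\varepsilon,\ (\nu_H)^E(x)=0\}$. This is an $H$-invariant, locally finite union of translates of $E$. In particular, $Z$ is closed and $\nu_H(Z)=0$. Let $\nu'$ be the restriction of $\nu$ to $Z$. Then $\nu'_H$ is concentrated on $Z$ and $\nu'_H\le\nu_H$, hence $\nu'_H=0$. Since $\nu'$ has the same expectation, $\nu'=0$ almost surely. Taking $\varepsilon=1,1/2,\dots$, we get (\ref{1}).

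Assertion (a) is the case $\nu=\mu$. For (b), apply (a) to $H'$ and the average of $\mu_H$ over $H'/H$. For (c), consider $\theta=(\mu_{H_1})_{H_2}$, which is invariant under $H_1+H_2$. By (\ref{1}), it has positive weight at each point of $X_{H_1}\cap X_{H_2}$. Since it is locally finite, $(H_1+H_2)/E$ is discrete, and (a) applies. In (d), the measure $\nu_{\Z v}$ is invariant under $E+\Z v$. It is positive on $(x+E)\cap B(x,1)$, because the mass of a compact set is upper semicontinuous under vague convergence. Again (a) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}]
Let $f*\delta_\Lambda=\gamma\ne 0$. The function $\varphi(x)=\prod_i\max(1-|x_i|,0)^2$ has a strictly positive Fourier transform. We shall only make assertions about the zeros of $\widehat f$, so we may replace $f$ by $f*\varphi$ and assume that $f$ is continuous. The vague closure of the set of translates of $\delta_\Lambda$ is compact, and hence it carries a translation invariant probability measure $\PP$. Its elements $\mu$ are uniformly sparse, have positive integer weights, and satisfy $f*\mu=\gamma$. In particular, they are nonzero, and taking expectations we see that $\widehat f(0)\ne0$. We apply Theorem \ref{Thm5}.

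Let $W\in\cW$ with $W\ne\R^d$, and put $H=H_W$. We show that $H$ is not active. Suppose that it is. Choose $v\notin\Q H$ and apply Theorem \ref{Thm4} to $c=\Delta_v*\delta_\Lambda$. This gives $v_1,\dots,v_k\notin\Q H$ and a compactly supported probability measure $\pi$ on some $H'=N^{-1}H$ such that
$$ \Delta_{v_1}*\dots*\Delta_{v_k}*\pi*\delta_\Lambda=0.$$
The equation persists if the $v_i$ are replaced by integer multiples. Since $\R^d/\Q H$ is a vector space over $\Q$, we may therefore assume that $v_J:=\sum_{i\in J}v_i\notin\Q H$ for all nonempty $J\subset\{1,\dots,k\}$. The equation also persists under translation, averaging and vague limits, and $\pi*\mu_{H'}=\mu_{H'}$. Hence the weight function $a=(\mu_{H'})^W\ge 0$ satisfies $\Delta_{nv_1}*\dots*\Delta_{nv_k}*a=0$, and thus
$$ a(x)\le\sum_{J\ne\emptyset}a(x-nv_J)\quad\mbox{for all }n\in\N.$$
For $x\in X$ we have $a(x)>0$, by Theorem \ref{Thm5}(b) and Lemma \ref{L1}(b). Now Lemma \ref{L1}(d) gives $X\subset\bigcup_J X_{W+\Z v_J}$, which contradicts Theorem \ref{Thm5}(c).

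Next we show, by descending induction on $\dim W$, that for each $W\in\cW$ there is $N\in\N$ with
\begin{equation}\label{2}
\widehat f=0\quad\mbox{on }(W+N^{-1}L)^*\setminus\{0\}.
\end{equation}
For $W=\R^d$, this is trivial. Otherwise, $\cM(f,H_W)$ is thin. Hence there are $N\in\N$ and finitely many vectors $w_j\in(L\cap W^+)\setminus W$ such that each $\xi\in(W+N^{-1}L)^*$ with $\widehat f(\xi)\ne0$ is orthogonal to some $w_j$. Then $\xi\in(W+\R w_j+N^{-1}L)^*$. After replacing $N$ by a multiple, the induction hypothesis for the subspaces $W+\R w_j$ gives $\xi=0$.

We use (\ref{2}) for $W=\{0\}$. Since $\widehat f$ has no zeros near $0$, the group $(N^{-1}L)^*$ is discrete, so that $U=\R^d$. By (\ref{2}), the Fourier series of $\sum_{\lambda\in N^{-1}L}f(\cdot-\lambda)$ reduces to its constant term, which is not zero. The same holds for the original function $f$.
\end{proof}

\section{Some Lemmas on Sparse Measures}\label{sec5}

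The first lemma is a version, for complex values, of a result of Kari and Szabados \cite{KS20}.

\begin{lemma}\label{L2}
Let $a:V\to\C$ take finitely many values, and let $g=\sum_{j=1}^k g_j\delta_{p_j}$ with $k\ge1$ and $g_j\in\C^\times$. If $g*a=0$, then $a$ is annihilated by a convolution of factors $\Delta_{M(p_i-p_j)}$ with $i\ne j$ and $M\in\N$.
\end{lemma}

\begin{proof}
Put $g^{(n)}=\sum_jg_j\delta_{np_j}$. The values of all the functions $g^{(n)}*a$ lie in one finite set. Consider the ring generated by the $g_j$, the values of $a$, and the inverses of the nonzero elements of this set. It is finitely generated, so its quotient by a maximal ideal is a finite field, say with $q$ elements. If $n$ is a power of $q$, then $g^{(n)}$ is congruent to the $n$th convolution power of $g$. Hence the values of $g^{(n)}*a$ lie in the maximal ideal, and therefore they are zero.

Suppose that $z\in(\C^\times)^k$ satisfies $\sum_jg_jz_j^n=0$ for all powers $n$ of $q$. By (L), this equation holds on an infinite arithmetic progression, and Vandermonde's determinant shows that $z_i/z_j$ is a root of unity for some $i\ne j$. By (B), there is one $M$ such that $\prod_{i<j}(1-z_i^Mz_j^{-M})$ vanishes at all these points $z$. By the Nullstellensatz, a power of this product lies in the ideal of Laurent polynomials generated by the sums $\sum_jg_jz_j^n$. It remains to substitute $\delta_{p_j}$ for $z_j$.
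\end{proof}

The next lemma replaces an arbitrary annihilator by a finitely supported one.

\begin{lemma}\label{L3}
Let $\Pi\subset V$ be a discrete subgroup which is active for $f\in C_c(V)$. Let $c$ be a $\Pi$-periodic measure of finite type with $f*c=0$. Then there are a finitely supported probability measure $\alpha$ on $\Q\Pi$ and vectors $v_1,\dots,v_n\notin\Q\Pi$, $n\ge0$, such that
$$ \Delta_{v_1}*\dots*\Delta_{v_n}*\alpha*c=0.$$
\end{lemma}

\begin{proof}
We may assume that $V=\R^r\times\R^s$ and $\Pi=\Z^r\times\{0\}$. For $m\in\Z^r$ and $y\in\R^s$, put
$$ c_m(y)=\sum_{x\in\R^r/\Z^r}c(x,y)e(-\langle m,x\rangle),\qquad h_m(y)=\int_{\R^r}f(x,-y)e(-\langle m,x\rangle)\,\D x.$$
The functions $h_m$ vanish outside a common ball $B(0,\rho)$, and $h_m\ne0$ for $m\in\cM:=\cM(f,\Pi)$. Since $f*c=0$, each translate $g$ of $h_m$ satisfies
\begin{equation}\label{3}
\sum_y c_m(y)g(y-t)=0\quad\mbox{for all }t\in\R^s.
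\end{equation}
In the first three steps we find a finite set $Q\subset\R^s$ such that, for each $m\in\cM$, equation (\ref{3}) has a nonzero solution supported in $Q$. For $s=0$ this is clear, so let $s\ge1$. Put $R=2\rho+1$ and $\varepsilon=R^{-s}/7$.

\step{Step 1:} Clusters. For $t\in\R^s$, list the atoms $(x,y)$ of $c$ modulo $\Pi$ with $y\in B(t,R+1)$. Their number $k$ is at most some $k_0$. For the $i$th atom, let $a_i$ be its weight, put $y_i(t)=y-t$, and define $z_i(t)\in(\C^\times)^r$ by $z_i(t)^m=e(-\langle m,x\rangle)$. We divide $\R^s$ into finitely many classes, on each of which $k$ and the $a_i$ are constant and each $y_i(t)$ varies in a set of diameter at most one.

On such a class, take the coarsest topology in which the sets $\{t:y_i(t)-y_j(t)=v\}$ and the zero sets of Laurent polynomials in $(z_1(t),\dots,z_k(t))$ are closed. It is induced from a finite product of cofinite and Zariski topologies and hence is Noetherian. Thus $\R^s$ is covered by finitely many irreducible sets $T$. For each $T$, call $i$ and $j$ equivalent if $y_i-y_j$ is constant on $T$. The equivalence classes are the {\em clusters} of $T$. Let $D$ be the finite set consisting of $0$ and all these constant differences, for all $T$. It does not depend on $m$.

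\step{Step 2:} Isolating a cluster. Fix $m\in\cM$. Let $I$ be a cluster of $T$, fix $i_0\in I$, and put $\omega(t)=(a_iz_i(t)^m)_{i\in I}$. The set of all $t\in T$ for which the differences $y_i(t)-y_{i_0}(t)$, $i\notin I$, avoid a given finite set is open and dense in $T$. The condition that $\omega(t)$ lie in a given linear subspace is closed. Hence we can successively choose $T_1,T_2,\dots\subset T$, each with at most $k_0$ elements, such that each $\omega(T_j)$ has the same linear hull as $\omega(T)$, and such that the sets
$$ P_j=\{y_i(t')-y_{i_0}(t'):i\notin I,\ t'\in T_j\}$$
are pairwise disjoint. They have at most $k_0^2$ elements.

Let $g$ be a solution of (\ref{3}) which vanishes outside $B(0,R)$, and let $t\in T$. We claim that
\begin{equation}\label{4}
g=0\mbox{ on }y_{i_0}(t)+P_j\mbox{ for some }j\quad\Longrightarrow\quad\sum_{i\in I}\omega_i(t)g(y_i(t))=0.
\end{equation}
Indeed, for $t'\in T_j$, apply (\ref{3}) at the point $t'+y_{i_0}(t')-y_{i_0}(t)$. Its distance from $t'$ is at most one, so only atoms listed for $t'$ contribute. The terms with $i\notin I$ vanish, and we get $\sum_{i\in I}\omega_i(t')g(y_i(t))=0$. Since $\omega(t)$ is a linear combination of the vectors $\omega(t')$, this proves (\ref{4}).

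\step{Step 3:} Truncation. Let $n_0$ be the total number of clusters, and choose $J$ with $n_0k_0^2(1-\varepsilon^{k_0^2})^J\le\varepsilon$. Let $P$ be the union of $\{0\}$ and the sets $P_1,\dots,P_J$ of all clusters. Let $G_0$ be the group generated by $D$, and $G$ the group generated by $D\cup P$. We construct a subset $Y\subset G$ at random, in three stages.

First, include the points of $G$ independently with probability $\varepsilon$. Second, for each $x\in G$ and each cluster for which none of the disjoint sets $x+P_1,\dots,x+P_J$ was fully included in the first stage, add $x+P_1$. Third, identify $G_0$ with some $\Z^p$ and partition each coset of $G_0$ in $G$ by a grid of cubes with a uniformly distributed offset. Add each point $x$ for which $x+D$ is not contained in the cube of $x$. We choose the side length, depending only on $D$ and $\varepsilon$, so that this has probability at most $\varepsilon$. Let $Q$ be the difference set of a cube; it is independent of $m$. Each point of $G$ belongs to $Y$ with probability at most $3\varepsilon$.

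Take a nonempty finite set $\Phi\subset G$ with $|\Phi+Q+P|\le2|\Phi|$, for instance a large box. For some realization of $Y$, the set $Y'=Y\cap(\Phi+Q+P)$ satisfies $|Y'|\le 6\varepsilon|\Phi|<R^{-s}|\Phi|$. Integrating over $u\in\R^s$, we find a point $u$ with
$$ |Y'\cap B(u,R)|<|\Phi\cap B(u,1)|.$$
We translate $G$, $Y$, $Y'$, $\Phi$ and the cubes by $-u$, and then put $\Phi_1=\Phi\cap B(0,1)$.

Choose a linear functional $\ell$ which is injective on $\Phi_1$. Choose $y_0$ with $h_m(y_0)\ne0$ such that $\ell(y_0)$ is very close to the maximum of $\ell$ on the support of $h_m$. If $\Phi_1$ is ordered by $\ell$, the matrix $(h_m(y_0+p-q))_{p,q\in\Phi_1}$ is triangular with nonzero diagonal. Hence the functions $h_m(y_0+\cdot-q)$, $q\in\Phi_1$, are linearly independent on $\Phi_1$. They solve (\ref{3}) and vanish outside $B(0,R)$. By the last displayed inequality, some linear combination $g$ of them vanishes on $Y'$, while $g(x_1)\ne0$ for some $x_1\in\Phi_1$.

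Let $K$ be the cube containing $x_1$, so that $K\subset x_1+Q$. We show that $g{\bf 1}_K$ solves (\ref{3}). Given $t\in T$, split the sum according to the clusters of $T$. A cluster $I$ contributes nothing unless $y_i(t)\in K$ and $g(y_i(t))\ne0$ for some $i\in I$. In that case $y_i(t)\notin Y$, and the third stage ensures that $y_j(t)\in K$ for all $j\in I$. By the first two stages, $y_{i_0}(t)+P_j\subset Y'$ for some $j$. Hence the contribution is zero by (\ref{4}). A translate of $g{\bf 1}_K$ is the required solution supported in $Q$.

\step{Step 4:} Dependence on $m$. Consider the rows $(c_m(t+q))_{q\in Q}$, $t\in\R^s$. Their entries are exponential sums $\sum a_iz_i^m$, with a bounded number of terms and with coefficients from a finite set. Thus the rows are parametrized by points of a finite disjoint union of complex tori. Let $Z$ be the Zariski closure of the set of parameters which occur. For fixed $m$, the rows belonging to $Z$ span the same space as the original rows. Its dimension is less than $|Q|$ if $m\in\cM$. Hence, for some $k<|Q|$, the set $\cM_k$ of all $m\in\cM$ for which this dimension equals $k$ is not thin.

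For any $k+1$ rows from $Z$, each minor of order $k+1$ is an exponential sum which vanishes on $\cM_k$, and hence on some $N!\,\Z^r$. By (B), applied to $Z^{k+1}$, one $N$ serves for all choices of rows. If all minors of order $k$ also vanished on subgroups of finite index, the same argument would give one such subgroup for all of them. This is impossible, since $\cM_k$ meets every subgroup of finite index. So there are $k$ rows from $Z$ and a minor of order $k$ which vanishes identically on no such subgroup. (For $k=0$, the minor is $1$.) Adjoin one more column and the row belonging to $t$, and expand the determinant. We obtain exponential sums $g_q$, independent of $t$, and $N\in\N$ such that
\begin{equation}\label{5}
\sum_{q\in Q}g_q(m)c_m(t+q)=0\quad\mbox{for }m\in N\Z^r,\ t\in\R^s.
\end{equation}
At least one $g_q$ vanishes identically on no subgroup of finite index.

Replace $N$ by a multiple, so that any two homomorphisms occurring in the $g_q$ either agree on $N\Z^r$ or have a quotient of infinite order, and collect those which agree. The homomorphisms occurring in $c_m$ have modulus one. By the linear independence of homomorphisms, (\ref{5}) remains true if we keep only those terms of the $g_q$ whose homomorphisms have one given modulus, and divide by this modulus. So we may assume that $g_q(m)=\sum_xg_{x,q}e(-\langle m,x\rangle)$, where not all $g_{x,q}$ are zero and where, for fixed $q$, the occurring points $x$ are distinct modulo $\Q^r$.

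Put $g=\sum g_{x,q}\delta_{(x,-q)}$, and let $\alpha$ be the uniform distribution on a system of representatives of $N^{-1}\Pi/\Pi$. Equation (\ref{5}) says that $g*\alpha*c=0$. The points of the support of $g$ are distinct modulo $\Q\Pi$, and Lemma \ref{L2} completes the proof.
\end{proof}

It is well known that invariant means decompose bounded solutions of $\Delta_{w_1}*\dots*\Delta_{w_n}*c=0$ into periodic functions (compare \cite{LR89}). Taking means may destroy sparseness, however, and we have to preserve it.

\begin{lemma}\label{L4}
For $w_1,\dots,w_n\in V\setminus\{0\}$ and $C>0$, there is $C'$ with the following property. Every $C$-sparse measure $c$ with $\Delta_{w_1}*\dots*\Delta_{w_n}*c=0$ is a sum of $C'$-sparse measures $c_1,\dots,c_n$, where $c_i$ has period $w_i$.
\end{lemma}

\begin{proof}
Fix an invariant mean on $\Z$. For a bounded function $a$ on $V$, let $A_ia(x)$ be the mean of $k\mapsto a(x-kw_i)$. The operators $A_i$ are positive and commute with translations. For a word $\tau=(i_1,\dots,i_l)$, put $A_\tau=A_{i_1}\cdots A_{i_l}$. Then $A_\tau a$ has period $w_i$ for each letter $i$ of $\tau$. If a set $S$ has at most $C$ points in each unit ball, then the sum of the values of $A_\tau{\bf 1}_S$ in a unit ball is at most $C$.

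Let $\cI$ be a family of subsets of $\{1,\dots,n\}$ which is closed under taking supersets. We prove the following by induction on $|\cI|$. {\em Given $\varepsilon\in(0,1)$ and $l\in\N$, we can write $c=c'+\sum_ic_i$, where $c_i$ has period $w_i$ and all terms are sparse with a constant independent of $c$, in such a way that $A_\tau{\bf 1}_{\supp c'}\le\varepsilon$ for each word $\tau$ of length at most $l$ whose set of letters belongs to $\cI$.} When $\cI$ contains all subsets, the empty word gives $c'=0$, which proves the lemma.

For $\cI=\emptyset$, take $c'=c$. Assume the assertion for $\cI$, and let $I$ be maximal among the sets not in $\cI$. Let $K$ be the number of words of length at most $l$ whose set of letters is $I$. Choose $\varepsilon'>0$ with $(2^nK+1)\varepsilon'<\varepsilon^2$, and apply the assertion for $\cI$ with $\varepsilon'$ and $2l+n$. The resulting $c'$ satisfies the same difference equation as $c$. Put
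$$ S=\supp c',\qquad h=\sum_\tau A_\tau{\bf 1}_S,\qquad S_1=\{x:h(x)>\varepsilon\},$$
where the sum extends over those $K$ words. The function $h$ and the set $S_1$ are invariant under the group $G_I$ generated by the $w_i$, $i\in I$, and $S_1$ has a uniformly bounded number of points in each unit ball.

For $x\in S_1$, consider
$$ \sum_{J\ne\emptyset,\ J\cap I=\emptyset}h\Big(x-\sum_{j\in J}k_jw_j\Big)$$
as a function of the integers $k_j$, $j\notin I$. Since $I\cup J\in\cI$, its iterated mean is at most $2^nK\varepsilon'<\varepsilon$. On each coset of $G_I$ in $S_1$, choose the $k_j$ so that this sum is less than $\varepsilon$, and let $b$ on this coset be the convolution of $c'$ with all $\Delta_{k_jw_j}$, $j\notin I$. Put $b=0$ outside $S_1$.

The convolution of the $\Delta_{w_i}$, $i\in I$, annihilates $b$. For $i\in I$, the function $A_ib$ has period $w_i$, and $b-A_ib$ is annihilated by the convolution of the remaining factors. Continuing in this way, we write $b$ as a sum of uniformly bounded periodic functions supported in $S_1$. We add them to the $c_i$ and replace $c'$ by $c'-b$, with support $S'$, say.

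Let $\tau$ have length at most $l$. If its set of letters is $I$, then $A_\tau{\bf 1}_{S'}\le\varepsilon$ holds on $S_1$ by the choice of the $k_j$, and outside $S_1$ because $h\le\varepsilon$ there. If its set of letters belongs to $\cI$, then ${\bf 1}_{S'}\le{\bf 1}_S+h/\varepsilon$ gives $A_\tau{\bf 1}_{S'}\le\varepsilon'+K\varepsilon'/\varepsilon\le\varepsilon$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm3}]
After convolving $f$ with $\Delta_v*\varphi$, where $v\ne0$ and $\varphi$ is as in Section \ref{sec4}, we have $0\ne f\in C_c(\R^d)$ and $f*c=0$. Then $\Pi=\{0\}$ is active, and Lemmas \ref{L3} and \ref{L4} apply.
\end{proof}

The last lemma of this section will show that finite type is preserved when we pass to a quotient space.

\begin{lemma}\label{L5}
Let $w_1,\dots,w_n$ be nonzero vectors spanning $V$, and put $\pi=\sigma_{w_1}*\dots*\sigma_{w_n}$. Let $C>0$, and let $\Gamma\subset\R$ be finite. There are only finitely many numbers $\gamma$ such that $\pi*c=\gamma\,\Ha^{\dim V}$ for some $C$-sparse measure $c$ with weights in $\Gamma$.
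\end{lemma}

\begin{proof}
A {\em flat} is a subspace spanned by some of the $w_i$. For a flat $F$, an {\em $F$-measure} is the product of Lebesgue measure on $F$ with a sparse measure on $F^\perp$. Let $\nu$ be an $F$-measure and $w_i\notin F$. On each translate of $F+\R w_i$, the measure $\sigma_{w_i}*\nu$ has the density
\begin{equation}\label{6}
x\mapsto {\rm dist}(w_i,F)^{-1}\sum_{0\le t<1}\nu^F(x-tw_i).
\end{equation}
If $\nu$ has period $w_i$, then $\sigma_{w_i}*\nu$ is an $(F+\R w_i)$-measure with these weights.

Let $c$ be as in the lemma. By induction on $\dim F$, we construct $F$-measures $u_F$ and $c_{F,i}$, for $w_i\notin F$, with sparseness constants independent of $c$, such that
\begin{equation}\label{7}
\begin{gathered}
u_{\{0\}}=c,\qquad u_F=\sum_{w_i\notin F',\ F'+\R w_i=F}\sigma_{w_i}*c_{F',i}\quad(F\ne\{0\}),\\
u_F=\sum_{w_i\notin F}c_{F,i}\quad(F\ne V),\qquad \Delta_{w_i}*c_{F,i}=0.
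\end{gathered}
\end{equation}
The first line defines $u_F$. Let $\pi_F$ be the convolution of the $\sigma_{w_i}$ with $w_i\in F$ and the $\Delta_{w_i}$ with $w_i\notin F$. For a proper subflat $F'$ of $F$, the measure $\pi_F*c_{F',i}$ is zero if $w_i\notin F$, and it equals $\pi_F*\sigma_{w_i}*c_{F',i}$ if $w_i\in F$. It follows that the sum of the measures $\pi_F*u_{F'}$ over the $j$-dimensional flats $F'\subset F$ is the same for all $j=0,\dots,\dim F$. Thus
\begin{equation}\label{8}
\pi_F*c=\pi_F*u_F.
\end{equation}
If $F\ne V$, the left side is a derivative of $\pi*c$ and hence zero. So $u_F$ is annihilated by the convolution of the $\Delta_{w_i}$, $w_i\notin F$, and Lemma \ref{L4}, applied in $F^\perp$, provides the $c_{F,i}$. For $F=V$, equation (\ref{8}) shows that $u_V$ has weight $\gamma$.

The derivation of (\ref{8}) is local. With $\rho=\sum_i\|w_i\|$, any $F$-measures which satisfy (\ref{7}) in $B(0,3\rho+1)$ satisfy $\pi*c=u_V$ near $0$.

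Now regard as unknowns the weight of $u_V$ and the nonzero weights of all the other $u_F$ and $c_{F,i}$ on those translates of $F$ which meet $B(0,4\rho+1)$. All other weights are set equal to zero. Using (\ref{6}), write out (\ref{7}) at each point of $B(0,3\rho+1)$. This is a system of linear equations in a bounded number of unknowns, with coefficients and constant terms from a fixed finite set. It has a solution. By locality, in {\em every} solution the weight of $u_V$ is equal to $\gamma$. Hence $\gamma$ is determined by the abstract linear system together with its distinguished unknown. Only finitely many such systems exist.
\end{proof}

\section{Proof of Theorem \ref{Thm4}}\label{sec6}

Put $E=H^0$. We call a measure {\em weakly admissible} if it is a convolution of factors of the kinds (i) and (ii) and of factors $\Delta_w$ with $w\in E\setminus\{0\}$.

\step{Step 1:} Under the assumptions of the theorem, $c$ has a weakly admissible annihilator.

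We prove this for all $\Pi$-periodic $c$, where $\Pi\subset H$ is a subgroup with $\Pi\cap E=\{0\}$, by descending induction on the rank of $\Pi$. The case $\Pi=\{0\}$ is the assertion. Since $\Pi$ embeds in $H/E$, it is discrete, and the restriction map ${\rm Hom}(H/E,\Z)\to{\rm Hom}(\Pi,\Z)$ has finite cokernel. This map sends $\cM(f,H)$ into $\cM(f,\Pi)$, so $\Pi$ is active. By Lemma \ref{L3}, after replacing $c$ by $\alpha*c$, we may assume that
$$ \Delta_{v_1}*\dots*\Delta_{v_n}*c=0\quad\mbox{with }v_i\notin\Q\Pi.$$
We use a second induction, on $n$. For $n=0$, we have $c=0$. For $n\ge1$, the measure $b=\Delta_{v_2}*\dots*\Delta_{v_n}*c$ is periodic under $\Pi+\Z v_1$. If $v_1\notin\Q H$, put $g=\Delta_{v_1}$. Otherwise, $\Pi'=\Pi+\Z Nv_1\subset H$ for some $N\in\N$. If $\Pi'$ contains a vector $w\in E\setminus\{0\}$, put $g=\Delta_w$. If it does not, the first induction applies to $b$ and $\Pi'$, which has larger rank than $\Pi$. In each case, we have a weakly admissible $g$ with $g*b=0$. The second induction now applies to $g*c$.

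\step{Step 2:} Choice of a direction space.

We identify the symmetric algebra of $E$ with the ring of differential operators along $E$ with constant coefficients. The operators $p$ which satisfy $p(\beta*c)=0$ for some $H$-admissible $\beta$ form an ideal $J$. We must show that $1\in J$. Let $J_0$ be the ideal generated by those elements of $J$ which are products of derivatives $\partial_w$, $w\in E\setminus\{0\}$, and suppose that $1\notin J_0$.

The ideal $J_0$ is generated by finitely many such products. Choosing one factor $\partial_w$ from each of them in all possible ways, and taking the linear hull of the chosen vectors, we obtain subspaces $W_1,\dots,W_k$ of $E$, with $k\ge1$. The ideal $J_0$ is contained in the prime ideal generated by each $W_i$, and its complex zero set is the union of the zero sets of these prime ideals.

Let $W$ be minimal among the $W_i$. For each $W_i\ne W$, choose $w_i\in W_i\setminus W$, and put $p=\prod\partial_{w_i}$. By the Nullstellensatz, there are $N\in\N$ and an admissible $\beta$ such that $\partial_w^Np^N(\beta*c)=0$ for all $w$ in a basis of $W$. The convolution of $p^N(\beta*c)$ with any test function is bounded, and a bounded polynomial on a line is constant. Therefore, $p^N(\beta*c)$ is $W$-invariant.

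For each factor $\partial_w$ of $p^N$, we convolve with $\sigma_w$. For each factor $\sigma_w$ of $\beta$ with $w\notin W$, we apply $\partial_w$. Finally, we convolve with the segments belonging to a basis of $W$. This gives a $W$-invariant measure
$$ \nu=\pi*g*c.$$
Here $\pi$ is a convolution of segments which span $W$, and $g$ is a convolution of factors of the kinds (i) and (ii) and of factors $\Delta_w$ with $w\in E\setminus W$.

\step{Step 3:} Passage to the quotient.

The measure $g*c$ is of finite type, and $\nu$ is concentrated on countably many translates of $W$. On $x+W$, the convolution of $\pi$ with the restriction of $g*c$ to $x+W$ is equal to $\nu^W(x)\Ha^{\dim W}$. By Lemma \ref{L5}, applied in $W$, the function $\nu^W$ takes only finitely many values. (For $W=\{0\}$, this is trivial.) Since the variation of $\nu$ is bounded on unit balls, $\nu^W$ is a measure of finite type on $V/W\cong W^\perp$.

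Let $\overline f\in C_c(V/W)$ be obtained by integrating $f$ along $W$. Then $\overline f*\nu^W=0$. The Fourier transform of $\overline f$ is the restriction of $\widehat f$ to $W^\perp\supset H^*$, so $H/W$ is active for $\overline f$. We apply Step 1 in $V/W$ and lift the resulting factors to $V$. This gives a measure $g'$ of the same form as $g$ with
$$ g'*g*\pi*c=0.$$
Writing $\Delta_w=\partial_w\sigma_w$ for the factors with $w\in E\setminus W$, we see that $J_0$ contains a product, possibly empty, of derivatives $\partial_w$ with $w\notin W$. Such a product does not belong to the prime ideal generated by $W$. This contradiction proves Theorem \ref{Thm4}. \qed

\section{Proof of Theorem \ref{Thm5}}\label{sec7}

We need an algebraic lemma, which turns linear relations between derivatives into relations between differences. We write $T^k$, $k\in\Z^n$, for the monomials of the ring $R$ of complex Laurent polynomials in $n$ variables.

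\begin{lemma}\label{L6}
Let $w,k_j\in\Z^n\setminus\{0\}$ and $\zeta,\eta_j\in\Q^n$ satisfy $\zeta\otimes w=\sum_j\eta_j\otimes k_j$. Then, for all sufficiently large $N$, the vector $(T^{N!w}-1)\zeta$ belongs to the submodule $M\subset R^n$ generated by the vectors $(T^{k_j}-1)\eta_j$.
\end{lemma}

\begin{proof}
The ideals $\{p\in R:p\,(T^{N!w}-1)\zeta\in M\}$ increase with $N$. It suffices to show that their union lies in no maximal ideal. A maximal ideal corresponds to a point $(e(\theta_1),\dots,e(\theta_n))$ with $\theta\in\C^n$. By faithful flatness, we may test membership in $M$ in the completed local ring $\C[[t_1,\dots,t_n]]$, where $T^k=e(k\cdot\theta)\exp(k\cdot t)$. For $k\ne0$, the element $T^k-1$ is a unit times $k\cdot t$ if $k\cdot\theta\in\Z$, and it is a unit otherwise.

\step{Case 1:} $w\cdot\theta\in\Q$. The vector $(w\cdot t)\zeta=\sum_j(k_j\cdot t)\eta_j$ lies in the completion of $M$, and $T^{N!w}-1$ is a multiple of $w\cdot t$ for large $N$.

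\step{Case 2:} $w\cdot\theta\notin\Q$. Choose a $\Q$-linear map $\ell:\C\to\Q$ with $\ell(1)=0$ and $\ell(w\cdot\theta)=1$. Applying it to the coordinates of $(w\cdot\theta)\zeta=\sum_j(k_j\cdot\theta)\eta_j$, we get $\zeta=\sum_j\ell(k_j\cdot\theta)\eta_j$. Whenever $\ell(k_j\cdot\theta)\ne0$, the element $T^{k_j}-1$ is a unit. Hence $\zeta$ itself lies in the completion of $M$.
\end{proof}

We turn to the proof of Theorem \ref{Thm5}. For a finite family $\cC$ of closed subgroups, put $X_\cC=\bigcap_{H\in\cC}X_H$.

\step{Step 1:} Choice of the lattice. Choose linearly independent vectors $v_1,\dots,v_n$, with $n\ge0$ as large as possible, such that $X_{\cC_0}$ is not null. Here $\cC_0$ consists of the subspaces $U_i={\rm lin}\{v_1,\dots,v_i\}$, $0\le i\le n$, and the groups $U_{i-1}+\Z v_i$, $1\le i\le n$. The choice $n=0$ is possible, since $X_{\{0\}}=\supp\mu$. Put $U=U_n$.

Consider the pairs $(\cC,L)$ in which $L$ is a lattice in $U$ and $\cC\supset\cC_0$ is a finite family of $L$-rational subgroups such that $X_\cC$ is not null. An example is $(\cC_0,\sum_i\Z v_i)$. Among these pairs, choose one for which the vector space
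$$ \fn=\{A\in{\rm End}(U):AH\subset H^0\mbox{ for all }H\in\cC\}$$
has the smallest dimension, and put $X=X_\cC$.

The space $\fn$ is closed under products. It is nilpotent, since $\fn U_i\subset U_{i-1}$. Hence $1+\fn$ is a group, and it maps each $H\in\cC$ onto itself. We identify $L$ with $\Z^n$. Then $\fn$ is defined by finitely many equations
\begin{equation}\label{9}
\eta_j(Ak_j)=0,
\end{equation}
where, for each $j$, there is $H\in\cC$ such that $0\ne k_j\in L\cap H$ and $\eta_j$ is a rational linear form vanishing on $H^0$.

Let $\cW$ be the family of all $L$-rational subspaces $W$ with $\fn W\subset W$, and put $W^+=\{w\in U:\fn w\subset W\}$. This is an $L$-rational subspace containing $W$, and assertion (a) is clear. If $W\subsetneq W'$ both belong to $\cW$, then $W'\cap W^+\ne W$, by nilpotency. Therefore, $W'$ can be reached from $W$ by finitely many {\em elementary steps}, each of which replaces a subspace $W$ by $W+\R w$ with $w\in(L\cap W^+)\setminus W$.

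\step{Step 2:} If $W\in\cW$, $X\subset X_W$ and $w\in(L\cap W^+)\setminus W$, then $X\subset X_{W+\Z w}$.

Let $\zeta$ be a rational linear form vanishing on $W$. The equation $\zeta(Aw)=0$ is a consequence of (\ref{9}), so $\zeta\otimes w$ is a rational linear combination of the tensors $\eta_j\otimes k_j$. We apply Lemma \ref{L6} to a basis of these forms $\zeta$ and interpret the monomials as translations. This gives $N\in\N$ and a finite set $K\subset L$, containing $0$ and $Nw$, with the following property. If $\psi:K\to U$ satisfies
\begin{equation}\label{10}
\psi(y)-\psi(y')\in H^0\quad\mbox{whenever }H\in\cC\mbox{ and }y-y'\in H,
\end{equation}
then $\psi(Nw)-\psi(0)\in W$.

Suppose that $X\setminus X_{W+\Z w}$ is not null. Write $a_H$ for the weight function of $\mu_H$ with respect to $H^0$. Let $Y$ be the set of all $x\in X\setminus X_{W+\Z w}$ such that, for each $H\in\cC\cup\{W\}$, we have $a_H(x)\ge\varepsilon$ and there is no $x'$ with $a_H(x')\ge\varepsilon$ and $0<{\rm dist}(x'-x,H^0)<\delta$. By local finiteness, $Y$ is not null for suitable $\varepsilon,\delta>0$. Since $a_H$ is $H$-invariant,
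\begin{equation}\label{11}
x,x'\in Y,\ h\in H\in\cC,\ \|x'-x-h\|<\delta\quad\Longrightarrow\quad x'-x-h\in H^0.
\end{equation}

The event that $Y$ meets $B(0,\delta/3)$ has positive probability. By (FK) and Fatou's lemma, the following therefore happens with positive probability: for all $m$ in a subset of $\N$ of positive upper density, there are points $x_y\in Y\cap B(my,\delta/3)$ for all $y\in K$. By (\ref{11}) with $H=\{0\}$, the point $x_0$ does not depend on $m$. By (\ref{11}) again, the map $\psi(y)=x_y-x_0-my$ has values in $U\in\cC$ and satisfies (\ref{10}). Hence $x_{Nw}\in x_0+mNw+W$, and so $a_W(x_0+mNw)\ge\varepsilon$ for all these $m$. Lemma \ref{L1}(d) gives $x_0\in X_{W+\Z w}$, a contradiction.

By Lemma \ref{L1}(b), the inclusion $X\subset X_W$ is thus preserved under elementary steps. It holds for $W=\{0\}$ and hence for all $W\in\cW$. Applying the present step to generators of $L\cap W^+$ and using Lemma \ref{L1}(c), we obtain assertion (b).

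\step{Step 3:} Proof of assertion (c). Let $W_0\in\cW$ and $v\in\R^d$, and suppose that $Y=X\cap X_{W_0+\Z v}$ is not null. We must show that $v\in\Q H_{W_0}$.

If $W\in\cW$, $Y\subset X_{W+\Z v}$ and $w\in L\cap W^+$, then Step 2 and Lemma \ref{L1}(c), (b) give
$$ Y\subset X_{W+\Z w+\Z v}\subset X_{W+\R w+\Z v}.$$
By elementary steps, it follows that
\begin{equation}\label{12}
Y\subset X_{W+\Z v}\quad\mbox{for all }W\in\cW\mbox{ with }W\supset W_0.
\end{equation}
In particular, $Y\subset X_{U+\Z v}\subset X_{U+\R v}$. The maximality of $n$ shows that $v\in U$.

We now prove that $v\in\Q H_W$ for all $W$ as in (\ref{12}), by descending induction on $\dim W$. For $W=U$, this has just been shown. Otherwise, let $W'=W+\R w$ arise by an elementary step. By the induction hypothesis, $\fn v\subset W'$, and $v\in tw+W+\Q L$ for some $t\in\R$.

\step{Case 1:} $\fn v\not\subset W$. Then $\fn v+W=W'$, so there is $A\in\fn$ with $Av\in-tw+W$. Thus $(1+A)v\in W+\Q L$. Since $1+A$ maps $W$ and each $H\in\cC$ onto itself, all members of $\cC'=\cC\cup\{W+\Z v\}$ are rational with respect to $L'=(1+A)^{-1}L$. By (\ref{12}), $X_{\cC'}$ is not null. The space associated with $(\cC',L')$ is $\{A'\in\fn:A'v\in W\}$, a proper subspace of $\fn$. This contradicts the choice made in Step 1.

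\step{Case 2:} $\fn v\subset W$, that is, $v\in W^+$. By (b), (\ref{12}) and Lemma \ref{L1}(c), the group $(H_W+\Z v)/W$ is discrete in $W^+/W$. It contains $H_W/W$, which is a lattice of full rank in this space. Hence $v\in\Q H_W$.

\vspace{2mm}

This completes the induction. Theorem \ref{Thm5} is proved, and with it Theorem \ref{Thm2}. \qed

\end{document}
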